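\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\np}{\nabla^{\perp}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\uL}{\underline{L}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}

\title[Critical exponent on manifolds with scale-invariant ends]
{The critical exponent for semilinear wave equations on manifolds with scale-invariant ends}
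\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study small solutions of $\pa_t^2u-\Delta_gu=|u|^p$ for metrics which are homogeneous of degree zero at infinity. This is the borderline case of the decay assumptions made on asymptotically Euclidean manifolds. We show that the Strauss exponent can then fail to be critical, in every dimension and for arbitrarily small perturbations of the flat metric. In dimensions two and three we find the exponent which replaces it. For a class of nontrapping metrics, small data global existence holds if and only if
$$\frac{n-1}{2}\,p-\frac{2}{p-1}>\frac1\ga\ ,$$
where $\ga\in(1/2,1)$ is a Lyapunov exponent measuring how light rays focus at infinity. For conformally flat ends $\ga$ is explicit, and every number strictly between the Strauss exponent and the conformal exponent is the critical power of some such metric.
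\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the critical power for the Cauchy problem
\begin{equation}\label{eq}
\begin{cases}
\Box u:=\pa_t^2u-\Delta_gu=|u|^p,\quad (t,x)\in[0,T)\times\R^n,\\
u(0)=\ep u_0,\quad \pa_tu(0)=\ep u_1,\qquad u_0,u_1\in C_0^\infty(\R^n),
\end{cases}
\end{equation}
when $n\ge2$ and the Riemannian metric $g$ is scale-invariant at infinity. The basic example is a medium whose index of refraction depends on the direction,
\begin{equation}\label{conf}
g=N(x/|x|)^2\,dx^2\quad\text{outside a compact set},\qquad 0<N\in C^\infty(\Sp^{n-1}).
\end{equation}
By a weak solution we mean a distributional solution $u\in L^p_{\rm loc}([0,T)\times\R^n)$ which, at time $t$, is supported within distance $t$ of the support of the data. The lifespan $T_\ep$ is the supremum of the $T$ for which one exists. The solutions constructed below are bounded, and hence belong to $C_tH^2\cap C^1_tH^1$ and are unique among bounded solutions.

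For the flat metric, the Strauss conjecture \cite{Strauss} says that the critical power is the positive root $p_c(n)$ of $(n-1)p^2-(n+1)p-2=0$. It is a theorem, due to John \cite{John}, Glassey \cite{Glassey}, Sideris \cite{Sideris}, Schaeffer \cite{Schaeffer}, Georgiev-Lindblad-Sogge \cite{GLS}, Yordanov-Zhang \cite{YZ} and Zhou \cite{Zhou}, among others.

On asymptotically Euclidean manifolds one assumes that
\begin{equation}\label{AE}
|\pa^\alpha(g_{jk}-\delta_{jk})|\le C_\alpha\langle x\rangle^{-\rho-|\alpha|}
\end{equation}
for some $\rho>0$, usually with further structure. Global existence for $p>p_c(n)$ and $n=3,4$ was obtained for nontrapping metrics by Sogge-Wang \cite{SW} and Wang-Yu \cite{WY}; see also Metcalfe-Wang \cite{MW}. Blow up for $p\le p_c(n)$ was proved by Wakasa-Yordanov \cite{WaYo} for exponentially decaying perturbations. Liu-Wang \cite{LW}, which is the starting point of the present work, allowed in addition a radial long range part, and in \cite{LW2} they constructed small blowing up solutions on general asymptotically flat space-times. In all of these results the threshold is $p_c(n)$, whatever the metric.

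It is natural to ask how far this universality goes, and the first case not covered is $\rho=0$. For lower order terms the scale-invariant case has been studied intensively, and it leads to shifted Strauss exponents; see, e.g., \cite{DLR} for damping and \cite{DFW} for the inverse-square potential. For the metric itself, it is known from the scattering theory of potentials of order zero that waves are channeled into preferred directions; see Herbst \cite{Herbst} and Hassell-Melrose-Vasy \cite{HMV}. To our knowledge, the effect of this on \eqref{eq} has not been determined.

To state the answer, we put $m=n-1$ and
$$G(p)=\frac m2\,p-\frac2{p-1}\ .$$
This function is increasing for $p>1$. For $1/2\le\ga\le1$ we define $p(n,\ga)$ by
\begin{equation}\label{pcrit}
\ga\,G\big(p(n,\ga)\big)=1 .
\end{equation}
Then $p(n,1)=p_c(n)$, and $p(n,1/2)=1+4/m$ is the conformal exponent.

We call the index $N$ \emph{admissible} if the eikonal equation on the sphere,
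\begin{equation}\label{eik}
e^{2w}(1+|\nabla_\om w|^2)=N^2,
\end{equation}
has a solution $w\in C^3(\Sp^m)$ with $\nabla_\om^2w>-\frac12I$. Every $N$ which is close to a constant in $C^{n+3}$ is admissible (Lemma \ref{lem-eik}). Let $\kappa$ be the largest eigenvalue of $-\nabla_\om^2\log N$, maximized over the critical points of $N$. We shall see that $0\le\kappa<1/4$, and we set
\begin{equation}\label{gamma}
\ga=\frac12+\sqrt{\frac14-\kappa}\ .
\end{equation}

\begin{thm}\label{thm-main}
Let $n=2$ or $3$, let $N$ be admissible, and let $g$ be a smooth nontrapping metric satisfying \eqref{conf}.
\begin{enumerate}
\item If $p>p(n,\ga)$, then \eqref{eq} has a global bounded solution for all sufficiently small $\ep$.
\item Suppose that $\kappa>0$ and that $\nabla_\om^2\log N=-\kappa I$ at some critical point of $N$. (The second condition is automatic when $n=2$.) Let $u_0,u_1\ge0$, not both zero. If $1<p\le p(n,\ga)$, then $T_\ep<\infty$ for every $\ep>0$. If $p_c(n)<p<p(n,\ga)$, then
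$$\lim_{\ep\to0}\frac{\log T_\ep}{\log(1/\ep)}=\frac p{1-\ga G(p)}\ .$$
\end{enumerate}
The finiteness of $T_\ep$ in (2) holds for all $n\ge2$, and without the nontrapping assumption.
\end{thm}

\begin{rem}
Take $N=e^{\kappa\om_n}$ with $\kappa>0$ small. Then $g$ can be chosen to satisfy \eqref{AE} with $\rho=0$ and constants $O(\kappa)$, and yet small solutions blow up for some $p>p_c(n)$. So smallness is no substitute for decay in \eqref{AE}, in any dimension. For $n=3$ the critical power is $1+\sqrt2+\kappa/2+O(\kappa^2)$.
\end{rem}

\begin{rem}\label{rem-all}
Given $\ga\in(1/2,1)$, define $N$ by \eqref{eik} with $w=(1-\ga)\om_n$. Then $N$ is admissible and satisfies the hypothesis of (2) with $\kappa=\ga(1-\ga)$. A nontrapping metric satisfying \eqref{conf} always exists (see \S\ref{sec-conf}). Hence, for $n=2,3$, every number in $(p_c(n),1+4/m)$ is the critical power of a smooth nontrapping metric which is uniformly equivalent to the flat one.
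\end{rem}

Theorem \ref{thm-main} follows from two results which require neither conformal flatness nor exact homogeneity. Consider the following assumptions, in which $\nabla$ is the Levi-Civita connection of $g$ and $c_0>0$.
\begin{itemize}
\item[(A1)] $g$ is smooth and uniformly elliptic, and $|\pa^\alpha g_{jk}|\le C_\alpha\langle x\rangle^{-|\alpha|}$ for all $\alpha$.
\item[(A2)] Outside a compact set there is a $C^3$ function $r>0$ such that $|\nabla r|_g=1$, $x\cdot\pa r\ge c_0|x|$, $|\pa^\alpha r|\le C|x|^{1-|\alpha|}$ for $|\alpha|\le3$, and
$$\nabla^2r\ge c_0r^{-1}(g-dr^2).$$
\item[(A3)] $g$ is nontrapping, and $x\cdot\pa g_{jk}\to0$ as $|x|\to\infty$.
\end{itemize}
Let $k(x)$ be the least eigenvalue of $r\nabla^2r$ on $\ker dr$, and let $\Phi_s$ be the flow of $r\nabla r$. We define the lower Lyapunov exponent
\begin{equation}\label{lyap}
\ga_g=\sup_{S>0}\ \liminf_{|x|\to\infty}\ \frac1S\int_0^Sk(\Phi_sx)\,ds .
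\end{equation}
Thus neighboring outgoing rays separate at least like $r^{\ga}$ for each $\ga<\ga_g$. Since the level sets of $r$ have area $O(r^m)$, we have $\ga_g\le1$.

\begin{thm}\label{thm-exist}
Let $n=2$ or $3$. Assume (A1)--(A3) and $\ga:=\ga_g>1/2$. If $p>p(n,\ga)$, then \eqref{eq} has a global bounded solution for all sufficiently small $\ep$. If $p_c(n)<p\le p(n,\ga)$ and $\nu>(1-\ga G(p))/p$, then for small $\ep$ there is a bounded solution on $[0,c\,\ep^{-1/\nu}]$, with $c>0$ independent of $\ep$.
\end{thm}

For blow up, focusing along a single ray is enough.

\begin{thm}\label{thm-blow}
Let $n\ge2$ and assume (A1), (A2). Suppose that there are $\ga\in(1/2,1)$, $\varrho>0$ and an integral curve $z(s)$ of $\nabla r$, with $r(z(s))=s$, such that
\begin{equation}\label{ray}
\big|s\nabla^2r-\ga(g-dr^2)\big|\le Cs^{-\varrho}\quad\text{at }z(s)\text{, for large }s.
\end{equation}
Let $u_0,u_1\ge0$, not both zero. If $1<p\le p(n,\ga)$, then $T_\ep<\infty$ for every $\ep>0$. If $1<p<p(n,\ga)$ and $\ep\le1$, then $T_\ep\le C\ep^{-p/(1-\ga G(p))}$.
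\end{thm}

\begin{rem}
Several cases are not settled here. We do not prove global existence for $n\ge4$. For $n=3$ we do not identify the critical power when the strongest focusing is anisotropic. We do not treat $\ga\le1/2$, and we do not determine the size of $T_\ep$ at $p=p(n,\ga)$.
\end{rem}

The exponent can be understood heuristically as follows. A linear wave is guided into a beam which, at time $t\simeq T$, has width $W=T^\ga$ and amplitude $T^{-m\ga/2}$. This beam fits into a Lorentz boosted cube of side $W$. On such a cube, every solution of the nonlinear equation satisfies $\iint|u|^p\les W^{m-2/(p-1)}$. The two facts are compatible for large $T$ only if $\ga G(p)\ge1$.

For Theorem \ref{thm-blow} we use positive solutions of $\Delta_g\phi=\la^2\phi$ as test functions. This idea goes back to \cite{YZ,Zhou}, and families with small $\la$ were used on manifolds in \cite{WaYo,LW}. The new points are that our solutions concentrate in the beam, and that we apply the cutoff argument of Mitidieri-Pokhozhaev \cite{MP} on boosted cubes.

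For Theorem \ref{thm-exist}, the main difficulty is that there are no rotation or Lorentz vector fields to commute with, and we differentiate the equation only in time. We use the $r^p$ multiplier of Dafermos-Rodnianski \cite{DR}, corrected by a weight built from \eqref{lyap}; it remains positive for all powers below $2\ga$. Multipliers of this kind were recently applied to the Strauss problem with damping by Adamson-Metcalfe-Wang \cite{AMW}. As in \cite{HMSSZ}, we work in mixed radial and angular norms. Ours are taken along outgoing cones, with the angular exponent close to $mp(p-1)/2$. For this exponent the linear estimate is sharp on beams of every width.

\subsubsection*{Outline}
In \S\ref{sec-geo} we fix notation and deduce Theorem \ref{thm-main} from the other two theorems. The test functions are constructed in \S\ref{sec-ell}, and Theorem \ref{thm-blow} is proved in \S\ref{sec-blow}. The weighted energy estimates are obtained in \S\ref{sec-energy}, and the main linear estimate in \S\ref{sec-linear}. The proof of Theorem \ref{thm-exist} is completed in \S\ref{sec-exist}.

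\section{The geometry at infinity}\label{sec-geo}

\subsection{Notation}
We write $\Delta=\Delta_g$, $\pa v=(\pa_tv,\nabla v)$ and $p'=p/(p-1)$. Integrals are taken with respect to the volume of $g$, and $A\les B$ means $A\le CB$.

Fix a large $R_0$ such that (A2) holds for $r\ge R_0/4$. By modifying $r$ in $\{r\le R_0/2\}$, we may assume that $r\in C^3(\R^n)$, $r\simeq\langle x\rangle$ and $|\nabla r|\le1$ everywhere. We put
$$V=\nabla r,\quad U=t-r,\quad L=\pa_t+V,\quad \uL=\pa_t-V,\quad \cL=L+\tfrac12\Delta r .$$
The function $U$ is nondecreasing along future causal curves. Its level sets are the cones $C_U$, and $v[U](x)=v(U+r(x),x)$ is the restriction of $v$ to $C_U$.

In the region $r\ge R_0/2$, let $S_s=\{r=s\}$ and let $\np$ be the gradient along $S_s$. There $\nabla_VV=0$, and
\begin{equation}\label{factor}
\Box=(\uL-\tfrac12\Delta r)\cL-\dv\np+O(r^{-2}),\qquad
\Box(\chi(U)v)=\chi\Box v+2\chi'\cL v,
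\end{equation}
where $O(r^{-2})$ is a multiplication operator.

The radial projection of $s^{-1}S_s$ onto $\Sp^m$ is uniformly bi-Lipschitz. So is the flow of $V$ from $S_s$ to $S_{s'}$ when $s\simeq s'$. On compact subsets of $\R^n\setminus0$, the rescaled objects $g(Tx)$ and $r(Tx)/T$ are bounded in $C^\infty$ and $C^3$ respectively. Hence the local estimates which we apply after rescaling have uniform constants.

\subsection{Conformally flat ends}\label{sec-conf}

\begin{lem}\label{lem-eik}
If $\log N$ is close enough to a constant in $C^{n+3}$, then $N$ is admissible.
\end{lem}

\begin{proof}
We may take the constant to be $0$. Solve
$$\pa_\tau w+w+\tfrac12\log(1+|\nabla_\om w|^2)=\log N,\qquad w|_{\tau=0}=0 .$$
As long as $\|w\|_{H^{n+3}}\le1$, the energy estimate for first order equations gives
$$\tfrac d{d\tau}\|w\|_{H^{n+3}}\le-\|w\|_{H^{n+3}}+C\|w\|_{H^{n+3}}^2+\|\log N\|_{H^{n+3}} .$$
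So $w$ is global and remains small in $H^{n+3}$. The function $\pa_\tau w$ solves a transport equation with damping coefficient $1$, and so it is $O(e^{-\tau})$. Therefore $w$ converges in $C^3$ to a small solution of \eqref{eik}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Conditions (A1) and (A3) are clear. Let $\varphi=\log N$ and $r=|x|e^{w(\om)}$, so that $|\nabla r|_g=1$ by \eqref{eik}. Differentiating \eqref{eik}, we find
\begin{equation}\label{dphi}
\nabla_\om\varphi=\Big(I+\frac{\nabla_\om^2w}{1+|\nabla_\om w|^2}\Big)\nabla_\om w .
\end{equation}
So $N$ and $w$ have the same critical points, and $\nabla_\om\varphi\cdot\nabla_\om w\ge0$.

The Euclidean Hessian of $r$ vanishes in the radial direction. On the tangent spaces of the round spheres it equals $|x|^{-1}e^w(I+\nabla_\om^2w+dw\otimes dw)>0$. On $\ker dr$, the $g$-Hessian is obtained from it by adding $|x|^{-1}e^w(\nabla_\om\varphi\cdot\nabla_\om w)\,dx^2\ge0$. This proves (A2).

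At a critical point, the eigenvalues $\ga_i>1/2$ of $r\nabla^2r$ on $\ker dr$ are those of $I+\nabla_\om^2w$. By \eqref{dphi}, the eigenvalues of $-\nabla_\om^2\varphi$ there are $\ga_i(1-\ga_i)$. It follows that $0\le\kappa<1/4$, and that the number $\ga$ in \eqref{gamma} is the minimum of $k$ over the critical points.

The function $k$ depends only on $\om$, and $\Phi_s$ projects to the flow
$$\dot\om=\nabla_\om w/(1+|\nabla_\om w|^2).$$
Since $w$ increases strictly along nonconstant orbits, every invariant probability measure is carried by the critical points. Weak limits of longer and longer orbit averages are invariant measures. Hence $\ga_g\ge\ga$, and the fixed points give $\ga_g\le\ga$.

Finally, under the hypothesis of (2), the radial ray through the given critical point satisfies \eqref{ray} with vanishing left side. The theorem now follows from Theorems \ref{thm-exist} and \ref{thm-blow}.
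\end{proof}

To complete Remark \ref{rem-all}, take $g=e^{2\chi\varphi}dx^2$. Here $\chi$ is radial, vanishes near $0$, equals $1$ near infinity, and $|x\cdot\pa\chi|$ is small. Along a unit speed geodesic we have $\frac d{dt}g(x,\dot x)=1+\varphi\,x\cdot\pa\chi\ge\frac12$, so $g$ is nontrapping.

\section{Positive solutions of $\Delta\phi=\la^2\phi$ concentrated in a beam}\label{sec-ell}

In this section and the next we work under the hypotheses of Theorem \ref{thm-blow}, and we may assume that $\varrho\le\min(1-\ga,2\ga-1)$. Weak solutions are supported in $\{U\ge-C_0\}$ for some $C_0$.

For large $r$, let $d(x)$ be the length of $y=x-z(r(x))$ in the constant metric $g(z(r(x)))$. On the remaining compact set let $d=0$. The set $\{d\le D\}\cap S_s$ has area $O(D^m)$. We have $Vy=V(x)-V(z(r))$, and the Lie derivative of $g$ along $V$ is $2\nabla^2r$. So Taylor's formula gives
$$Vd^2=2\nabla^2r|_{z(r)}(y,y)+O(d^3/r^2).$$
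Consequently, for large $r$,
\begin{gather}
|\nabla d^2|\les d,\qquad|\nabla^2d^2|\les1,\qquad|Vd^2|\les d^2/r,\label{d1}\\
rVd^2\le(2\ga+Cr^{-\varrho}+Cd/r)\,d^2,\qquad r\Delta r\ge m\ga-Cr^{-\varrho}-Cd/r .\label{d2}
\end{gather}

\begin{lem}\label{lem-phi}
Given $K,M\ge1$, there are $S_0$ and $C$ with the following property. Let $S\ge S_0$, $T\ge100S$, $\la=S^{1-2\ga}$ and $W=T^\ga$. Then $\Delta\phi=\la^2\phi$ has a positive solution in $\{r<4T\}$ such that
\begin{equation}\label{phi-low}
\phi\ge C^{-1}S^{-m\ga/2}e^{\la r}\qquad\text{if } S/2\le r\le3S,\ d\le KS^\ga,
\end{equation}
and, for $T\le t\le2T$ and $U\ge-C_0$,
\begin{equation}\label{phi-up}
e^{-\la t}\phi\le C\,T^{-m\ga/2}e^{-\la U/2}(1+d^2/W^2)^{-M}.
\end{equation}
\end{lem}

The proof is by barriers, and rests on the identity
\begin{equation}\label{conj}
(\Delta-\la^2)(e^{\la r}A)=e^{\la r}\big[\la(2VA+A\Delta r)+\Delta A\big].
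\end{equation}
Note that $\la S=S^{2-2\ga}$ is large.

\subsection{The lower bound}
For $r\ge S/4$, and with a constant $C_1$ to be chosen, put
$$h(r)=e^{-C_1(S/r)^\varrho},\qquad \iota(r)=\frac{rh'}h=C_1\varrho\Big(\frac Sr\Big)^\varrho,\qquad K_1=\frac{8K^2}{h(S/4)},$$
$$\Theta=\frac{d^2}{K_1h\,r^{2\ga}},\qquad A=h\,r^{-m\ga/2}(1-\Theta)_+^3 .$$
The number $K_1$ does not depend on $S$, and $K_1h\ge1$. On the support of $A$ we have $d/r\le K_1^{1/2}r^{-\varrho}$. So for large $S$, \eqref{d2} gives $rV\Theta\le-\iota\Theta/2$ and $r\Delta r\ge m\ga-\iota$ there. Hence
$$r(2VA+A\Delta r)\ge \iota\,h\,r^{-m\ga/2}\big[(1-\Theta)_+^3+3\Theta(1-\Theta)_+^2\big]\ge \iota\,h\,r^{-m\ga/2}(1-\Theta)_+^2 .$$
In $\Delta A$, the term containing $|\nabla\Theta|^2$ is nonnegative. By \eqref{d1}, the other terms give
$$\Delta A\ge-C_2\,r^{-2\ga}\,h\,r^{-m\ga/2}(1-\Theta)_+^2$$
for large $S$, with $C_2$ independent of $C_1$ and $K$. Since $\varrho\le2\ga-1$, we have $\la\iota/r\ge C_2r^{-2\ga}$ once $C_1\varrho\ge4C_2$. By \eqref{conj}, $e^{\la r}A$ is then a subsolution for $r\ge S/4$.

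Let $\phi>0$ solve $\Delta\phi=\la^2\phi$ in $\{r<4T\}$, with $\phi=e^{\la r}A$ on $S_{4T}$. Positive constants are supersolutions, so the maximum principle gives
$$\phi\ge e^{\la r}A-e^{\la S/4}(S/4)^{-m\ga/2}\qquad\text{for }r\ge S/4 .$$
In the region of \eqref{phi-low} we have $\Theta\le1/2$ and $\la(r-S/4)\ge\la S/4\gg1$. This proves \eqref{phi-low}.

\subsection{The upper bound}
Let $\bar\phi=e^{\la r}(T/r)^{M'}(1+d^2/W^2)^{-M}$. By \eqref{conj} and \eqref{d1},
$$(\Delta-\la^2)\bar\phi\le\Big[\frac{\la(C_M-2M')}r+\frac{C_M}{W^2}+\frac{C_{M,M'}}{r^2}\Big]\bar\phi .$$
For $S\le r\le4T$ we have $W^{-2}\le4\la/r$ and $r^{-2}\le(\la S)^{-1}\la/r$. So $\bar\phi$ is a supersolution there, if we choose first $M'$ and then $S_0$ large.

Let $\chi$ vanish on $[0,1]$ and equal $1$ on $[2,\infty)$. The commutator of $\Delta$ with $\chi(r/S)$, applied to $\bar\phi$, is $O(\la^2e^{2\la S}(T/S)^{M'})$. Hence $\chi(r/S)\bar\phi+Ce^{2\la S}(T/S)^{M'}$ is a supersolution in all of $\{r<4T\}$. Comparing boundary values, we get
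$$\phi\les T^{-m\ga/2}\big[\chi(r/S)\bar\phi+e^{2\la S}(T/S)^{M'}\big].$$
We have $T/S\le\la T$ and $\la T\ge T^{2-2\ga}$. So $e^{-\la T/8}$ absorbs any fixed power of $T/S$ or of $T$. This gives \eqref{phi-up} for the constant term, and for the first term when $r\le T/2$. When $r\ge T/2$ the bound for the first term is immediate. \qed

\section{Proof of the blow up}\label{sec-blow}

Let $u$ be a weak solution on $[0,3T]$, with $T$ large. We put $\beta=1-\ga G(p)$, $W=T^\ga$, and
$$\Xi=1+\frac{T|U|}{W^2}+\frac{d^2}{W^2},\qquad \Xi_0=1+|U|+\frac{d^2}{W^2}\ge\Xi .$$
We claim that, for some $M_0=M_0(n,p)$,
\begin{align}
\int_T^{2T}\!\!\int|u|^p\,\Xi^{-M_0}&\les W^{m-\frac2{p-1}},\label{KO}\\
\int_T^{2T}\!\!\int|u|^p\,\Xi_0^{-M_0-1}&\ges\ep^pT^{1+m\ga(1-\frac p2)}=\ep^p\,T^\beta\,W^{m-\frac2{p-1}} .\label{low}
\end{align}
Together they give $\ep^pT^\beta\les1$, which is Theorem \ref{thm-blow} for $p<p(n,\ga)$.

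\subsection{Proof of \eqref{KO}}
Let $W\le D\le T/10$, and consider
$$f_1=t/T,\qquad f_2=TU/D^2,\qquad f_3=d^2/D^2$$
on the set where $1/2\le f_1\le5/2$ and $|f_2|,f_3\le2$. This set has volume $O(D^{m+2})$. Let $Q$ be the Lorentzian inner product of covectors. We have $Q(dU,dU)=0$, $\Box U=\Delta r$ and $|Q(dU,d(d^2))|=|Vd^2|$. So \eqref{d1} yields
$$|\Box f_i|+|Q(df_i,df_j)|\les D^{-2}.$$
Let $\Psi$ be the $2p'$-th power of a product of cutoff functions of $f_1,f_2,f_3$. Then $|\Box\Psi|\les D^{-2}\Psi^{1/p}$, and
$$\iint|u|^p\Psi=\iint u\,\Box\Psi\les D^{-2}\Big(\iint|u|^p\Psi\Big)^{1/p}D^{(m+2)/p'} .$$
So the integral of $|u|^p$ over $\{T\le t\le2T,\ \Xi\le D^2/W^2\}$ is $O(D^{m-2/(p-1)})$. With a cutoff in $t$ alone, the same argument bounds the integral over $\{T\le t\le2T\}$ by $CT^{m-2/(p-1)}$. Summing over $D=2^jW$, we obtain \eqref{KO}.

\subsection{Proof of \eqref{low}}
If $\phi$ is as in Lemma \ref{lem-phi}, then $I(t)=\int u\phi$ satisfies $I''-\la^2I=\int|u|^p\phi$. Thus
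\begin{equation}\label{I}
I(t)=\ep\int\Big(u_0\cosh\la t+u_1\frac{\sinh\la t}\la\Big)\phi+\int_0^t\frac{\sinh\la(t-t')}\la\int|u|^p\phi\ dt' ,
\end{equation}
and both terms are nonnegative.

Take $K=1$, $M$ large and $S=S_0$. By \eqref{phi-low} and Harnack's inequality, $\phi\ges1$ on the support of the data, uniformly in $T$. So $e^{-\la t}I(t)\ges\ep$ for $t\ge1$. By \eqref{phi-up} and H\"older's inequality,
$$\ep T\les T^{-m\ga/2}\int_T^{2T}\!\!\int|u|\,\Xi_0^{-M}\les T^{-m\ga/2}(TW^m)^{1/p'}\Big(\int_T^{2T}\!\!\int|u|^p\,\Xi_0^{-M_0-1}\Big)^{1/p}.$$
This is \eqref{low}.

\subsection{The critical case}
Now let $\beta=0$, and suppose that $u$ is global for some $\ep>0$. In this subsection, constants may depend on $\ep$.

By \eqref{KO}, the region $\Xi_0\ge K$ contributes at most $CK^{-1}W^{m-2/(p-1)}$ to \eqref{low}. So there is a $K$ such that, for all large $S$,
$$\iint_{S\le t\le2S,\ |U|\le K,\ d\le KS^\ga}|u|^p\ges S^{1+m\ga(1-p/2)} .$$
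Apply Lemma \ref{lem-phi} with this $K$, for all large dyadic $S\le T/100$. Denote the solutions by $\phi_S$, and put $\la_S=S^{1-2\ga}$. The equation $\beta=0$ is equivalent to $1-m\ga(p-1)/2=(1-2\ga)/p$. Hence \eqref{phi-low} and the second term of \eqref{I} give
$$e^{-\la_St}\int u\phi_S\ges\la_S^{-1}S^{1-m\ga(p-1)/2}=\la_S^{-1/p'},\qquad T\le t\le2T .$$
The $\la_S$ form a geometric sequence in $[T/W^2,1]$. So by \eqref{phi-up},
$$\sum_S\la_S^{1/p'}e^{-\la_St}\phi_S\les T^{-m\ga/2}(1+|U|)^{-1/p'}\,\Xi^{-M}.$$
There are about $\log T$ terms in the sum. With $M$ large, H\"older's inequality and \eqref{KO} therefore give
$$T\log T\les T^{-m\ga/2}\,(TW^m\log T)^{1/p'}\,W^{(m-\frac2{p-1})/p}=T(\log T)^{1/p'} .$$
This is false for large $T$, and Theorem \ref{thm-blow} is proved. \qed

\section{Weighted energy estimates}\label{sec-energy}

From now on we work under the hypotheses of Theorem \ref{thm-exist}. The letters $R,R',T$ denote numbers $\ge R_0$, which are of the form $2^jR_0$ whenever they index a set or a sum. We put
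$$\cA_{R_0}=\{r<2R_0\},\qquad\cA_R=\{R\le r<2R\}\quad\text{for }R>R_0 .$$
Let $\Box^{-1}$ be the forward solution operator, and let
$$|\bar\pa v|^2=|\pa v|^2+2\,\pa_tv\,Vv\ \ge\ |\nabla v+\pa_tv\,V|^2 .$$
This is the density of the energy flux through $C_U$. For $r\ge R_0/2$ it equals $|Lv|^2+|\np v|^2$.

In this section, $F\in L^2(\R^{1+n})$ and $v=\Box^{-1}F$, where
\begin{equation}\label{slab}
\operatorname{supp}F\subset\{10R_0\le U\le13R_0,\ x\in\cA_R\}.
\end{equation}
Then $v$ is supported in $\{U\ge10R_0,\ t\ge R\}$, and $F=0$ for $t\ge15R$.

\begin{prop}\label{prop-energy}
Let $1\le c<2\ga$ and $\delta>0$. If $R_0$ is large enough, then for $t\ge R$ and all $U'$,
\begin{multline*}
\int U^c|\pa v(t)|^2+\int_{U\le t/4}t^c|\np v(t)|^2+\int_{C_{U'}\cap\{4U'\le t'\le t\}}r^c|\cL v|^2\\
\les R^c(t/R)^\delta\|F\|_{L^2}^2 .
\end{multline*}
Here $t'$ is the time variable on the cone, and the implicit constant is independent of $R$.
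\end{prop}

We need three lemmas.

\subsection{The $L^2$ norm}

\begin{lem}\label{lem-L2}
For every $\delta>0$ we have $\|v(t)\|_{L^2}\les R(t/R)^\delta\|F\|_{L^2}$. Suppose in addition that $R>R_0$, and that for each $t',s$ and all $f$,
$$\Big|\int_{S_s}F(t')f\Big|\le H(t',s)\|\np f\|_{L^2(S_s)},$$
where $H$ is supported where $10R_0\le t'-s\le13R_0$. Then $\|v(t)\|_{L^2}\les\|H\|_{L^2(dt'ds)}$.
\end{lem}

\begin{proof}
Let $\Box f=0$, with $f(t)=0$ and $\pa_tf(t)=f_1\in C_0^\infty$. Then $|\int v(t)f_1|=|\iint_{t'\le t}Ff|$. The energy identity gives
$$\int_{C_U\cap\{t'\le t\}}|\bar\pa f|^2\le\|f_1\|_{L^2}^2 ,$$
and the second assertion follows. Next, extend $f[U]$ by zero to the region $U+r>t$. We obtain an $H^1$ function, supported in $\{r\le t\}$, whose gradient has $L^2$ norm at most $\|f_1\|_{L^2}$. By the H\"older and Sobolev inequalities, its $L^2(\cA_R)$ norm is $\les R(t/R)^\delta\|f_1\|_{L^2}$. This gives the first assertion.
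\end{proof}

\subsection{A weak form of local energy decay}

\begin{lem}\label{lem-LE}
For each $\theta>0$ there is $\eta>0$ such that, for all large $T$ and all solutions of $\Box f=0$ with data in $H^1\times L^2$,
$$\int_0^T\!\!\int_{|x|\le\eta T}|\pa f|^2\le\theta\,TE,\qquad E=\|\pa f(0)\|_{L^2}^2 .$$
\end{lem}

\begin{proof}
\emph{Step 1: fixed compact sets.} We use the following special case of the main theorem of Ito-Skibsted \cite{IS}. Suppose that a complete connected manifold carries a smooth unbounded function $\tilde r\ge1$ such that, as $\tilde r\to\infty$,
$$|d\tilde r|\to1,\quad \tilde r\,\nabla|d\tilde r|^2\to0,\quad\nabla^2\tilde r^2\ges g,\quad\Delta\tilde r^2=O(1),\quad d\Delta\tilde r^2\to0 .$$
Then $-\Delta$ has no positive eigenvalues. This applies here, with $\tilde r$ a smooth function which approximates $r$ closely in $C^3$. So the unitary wave group $\mathcal U(t)$ on the energy space has purely continuous spectrum.

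Let $\chi\in C_0^\infty$ with $0\le\chi\le1$, and let $\mathcal C$ map Cauchy data to $\chi\pa f\in L^2$. Data in the range of $\mathcal C^*$ are smooth off the support of $\chi$. By nontrapping and propagation of singularities, there is a $t_1$ such that $\mathcal C\,\mathcal U(t)\,\mathcal C^*$ is compact for $|t|\ge t_1$. Let $\mathcal D=(\mathcal C\,\mathcal U(jt_1))_{1\le j\le J}$. Then $\mathcal D\mathcal D^*$ is diagonal modulo compact operators, so its essential norm is at most $1$. Hence $\mathcal D^*\mathcal D\le2+\mathcal K$ with $\mathcal K$ of finite rank.

By the RAGE theorem, the averages of $\mathcal U(-t)\mathcal K\,\mathcal U(t)$ over $[0,T]$ tend to zero in norm. The corresponding averages of $\mathcal D^*\mathcal D$ and of $J\mathcal C^*\mathcal C$ differ by $O_J(1/T)$. As $J$ is arbitrary, we conclude that
\begin{equation}\label{rage}
\int_0^T\|\chi\pa f\|_{L^2}^2\,dt=o(T)\,E,\quad\text{uniformly in }f .
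\end{equation}

\emph{Step 2: high frequencies.} Let $\eta_0$ be small and $D_j=\eta_0^jT$. Split $f$ according to the spectrum of $\sqrt{-\Delta}$ at $1/D_2$. For the high frequency part we have $\|f(t)\|_{L^2}\le D_2E^{1/2}$. Let $X=x\cdot\pa$ and $h=\langle x/D_1\rangle^{-\sigma}\langle x/T\rangle^{-1}$, with $\sigma>0$ small and fixed. Integration by parts gives
\begin{multline*}
-\frac d{dt}\int h\,\pa_tf\Big(Xf+\frac m2f\Big)=\int h\Big[\langle\nabla_{\nabla f}X,\nabla f\rangle+\frac{\dv X-m}2\big(|\pa_tf|^2-|\nabla f|^2\big)\Big]\\
+O\Big(\int|x||\nabla h||\pa f|^2+|\nabla h||f||\nabla f|\Big).
\end{multline*}
By (A3), $\nabla X\to I$ at infinity. So the bracket is at least $\frac14|\pa f|^2$ outside a fixed compact set. Moreover
$$|x||\nabla h|\les\sigma h+\eta_0^\sigma,\qquad|x|h\le\eta_0^\sigma T,\qquad|\nabla h|\les D_1^{-1}.$$
Integrating in time and using \eqref{rage}, we get
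$$\int_0^T\!\!\int_{|x|\le D_1}|\pa f|^2\les(\eta_0^\sigma+o(1))\,TE .$$

\emph{Step 3: low frequencies.} For the low frequency part, $\|\nabla\pa_tf\|_{L^2}+\|\Delta f\|_{L^2}\les E^{1/2}/D_2$. The H\"older and Gagliardo-Nirenberg inequalities give $\int_{|x|\le D_4}|\pa_tf|^2\les\eta_0^2E$.

On the ball $\{|x|\le D_3\}$, compare $f$ with the $g$-harmonic function which has the same boundary values. The difference has Dirichlet integral $\les D_3^2\|\Delta f\|_{L^2}^2\les\eta_0^2E$. By Morrey's decay estimate for uniformly elliptic equations, the harmonic function has Dirichlet integral $\les\eta_0^\alpha E$ on $\{|x|\le D_4\}$, for some $\alpha>0$. The lemma follows with $\eta=\eta_0^4$.
\end{proof}

\subsection{The good derivatives in the interior}

\begin{lem}\label{lem-int}
Let $0<\eta_1<1/4$ and $\theta>0$. There is a $K_\theta$ such that, for $T\ge K_\theta R$,
$$\int_T^{2T}\!\!\int_{U\ge\eta_1t}|\bar\pa v|^2\le\theta\,T\sup_{T/2\le t\le3T}\int_{U\ge\eta_1t/2}|\pa v(t)|^2+\frac{C_\theta}T\sup_{t\le3T}\|v(t)\|_{L^2}^2 .$$
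\end{lem}

\begin{proof}
Consider first the region $r\le\eta T$. Divide $[T,2T]$ into ten equal intervals. On each one, apply Lemma \ref{lem-LE} to the Cauchy data of $v$, cut off smoothly between $r=T/4$ and $r=T/2$. By finite speed of propagation, this gives the required bound for a suitable $\eta=\eta(\theta)$.

Let $\Omega$ be the remaining region, where $r\ge\eta T$. Consider a light ray $(t,x(t))$ through a point near $\Omega$, at which $|\dot x-V|\ge\theta'$. By (A2), $\ddot r\ge c_0(1-\dot r^2)/r$ along the ray. So $r^{2c_0}(1-\dot r^2)$ is nonincreasing in $t$ while $\dot r\ge0$. If $\dot r\le0$ at some time, then $\dot r\le0$ at all earlier times. It follows that the whole past of the ray stays in $\{r\ge c'T\}$, where $c'=c'(\eta,\theta')>0$. At time $c'T/2$ the ray is therefore outside the support of $v$. If $K_\theta$ is large, $F$ vanishes for $t\ge c'T/4$.

Now rescale by $T$. Choose a pseudodifferential cutoff $A$ of order zero, with kernel supported near $\Omega\times\Omega$. We take it microsupported within an angle $C\theta'$ of $\pm dU$, and equal to the identity over $\Omega$ on the covectors of the rays with $|\dot x-V|\le2\theta'$. The symbols of $L$ and $\np$ vanish at $dU$. So G\aa rding's inequality gives
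$$\|\bar\pa Av\|_{L^2}\le C\theta'\|\pa v\|_{L^2(\Omega^*)}+C_{\theta'}\|v\|_{L^2(\Omega^*)},$$
where $\Omega^*$ is a small neighborhood of $\Omega$ and $C$ is independent of $\eta$ and $\theta'$.

Every covector over $\Omega$ in the microsupport of $1-A$ is either noncharacteristic, or lies on one of the rays considered above. By the elliptic estimate and the estimate for propagation of singularities \cite[\S26.1]{Ho},
$$\|(1-A)v\|_{H^1(\Omega)}\le C_{\eta,\theta'}\|v\|_{L^2(\{t\le3\})} .$$
Taking $\theta'$ small and undoing the scaling, we obtain the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop-energy}}
We may assume that $F$ is smooth and that $\delta$ is small. Choose $\ga'$ with $c<2\ga'<2\ga$. By \eqref{lyap}, there is an $S$ such that $\frac1S\int_0^Sk(\Phi_sx)\,ds\ge\ga'$ for $r\ge R_0$, after enlarging $R_0$. Define
$$\log\psi(x)=-\frac2S\int_0^S(S-s)\,k(\Phi_sx)\,ds .$$
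Then $\psi\simeq1$ and $|\nabla\psi|\les1/r$. Integration by parts in $s$ gives
\begin{equation}\label{psi}
2k-rV\log\psi=\frac2S\int_0^Sk(\Phi_sx)\,ds\ge2\ga' .
\end{equation}
Let $\rho=\psi\,r^c\zeta(U/t)$, where $\zeta\ge0$ is smooth, $\zeta(s)=e^{-Ks}$ on $[0,1/4]$, and $\zeta(s)=0$ for $s\ge1/2$. On the intersection of the supports of $\rho$ and $v$ we have $r\ge t/2\ge5R_0$.

We multiply the equation by $2\rho\,\cL v$, and use \eqref{factor} together with
$$\langle\np v,\nabla Lv\rangle=\tfrac12L|\np v|^2+\nabla^2r(\nabla v,\nabla v).$$
With $\Dv$ the space-time divergence, the result is
\begin{equation}\label{id1}
\Dv P+B=2\rho\,\cL v\,F+O\big(\rho\,r^{-2}|v|(|\cL v|+|\np v|)\big),
\end{equation}
where
\begin{align*}
P&=\rho|\cL v|^2\uL+\rho|\np v|^2L-2\rho\,\cL v\,\np v,\\
B&=-(\uL\rho)|\cL v|^2+2\rho\nabla^2r(\nabla v,\nabla v)-(L\rho)|\np v|^2+2\cL v\,\langle\np\rho,\np v\rangle .
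\end{align*}
We have $dt(P)=\rho(|\cL v|^2+|\np v|^2)$ and $dU(P)=2\rho|\cL v|^2$. For $U\le t/4$,
$$-r\uL\log\rho\ge K-C,\qquad rL\log\rho\le c+rV\log\psi+KU/t,\qquad r|\np\log\rho|\le C,$$
with $C$ independent of $K$. By \eqref{psi}, we can choose first $K$ large and then $\eta_1$ small, so that
\begin{equation}\label{pos}
B\ges r^{c-1}(|\cL v|^2+|\np v|^2)\qquad\text{for }U\le\eta_1t .
\end{equation}

The standard energy current $P_0=|\pa v|^2\pa_t-2\pa_tv\nabla v$ satisfies
\begin{equation}\label{id2}
\Dv(U^cP_0)=cU^{c-1}|\bar\pa v|^2+2U^c\pa_tv\,F .
\end{equation}
Add a small multiple of \eqref{id2} to \eqref{id1}, and integrate over $\{U\le U',\ t'\le t\}$. All boundary terms are nonnegative. Let $\mathcal E(t)$ be their supremum over $U'$ and over times up to $t$. It controls the left side of the proposition.

We estimate the remaining terms. Those which do not contain $F$ are absorbed by \eqref{pos} in the region $U\le\eta_1t'$, up to an error $Ct'^{\,c-3}v^2$. In the region $U\ge\eta_1t'$ they are $O(t'^{\,c-1}|\bar\pa v|^2+t'^{\,c-3}v^2)$. By Lemma \ref{lem-L2}, and since $c<2$,
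$$\iint t'^{\,c-3}v^2\les R^c\|F\|_{L^2}^2 .$$
The terms with $F$ are $\les R^{c/2}\|F\|_{L^2}\,\mathcal E(t)^{1/2}$. For the one in \eqref{id1} we use the flux through the cones, and the fact that $U$ ranges over a bounded interval in \eqref{slab}. For the one in \eqref{id2} we use the energy on time slices, and $c\ge1$. Therefore
$$\mathcal E(t)\les\cM(t):=R^c\|F\|_{L^2}^2+\int_R^t\!\!\int_{U\ge\eta_1t'}t'^{\,c-1}|\bar\pa v|^2 .$$

Since $\cM'\les\mathcal E/t\les\cM/t$, we have $\cM(2t)\les\cM(t)$. So Lemmas \ref{lem-int} and \ref{lem-L2} give, for $T\ge K_\theta R$,
$$\cM(2T)\le(1+C\theta)\cM(T)+C_\theta R^c\|F\|_{L^2}^2 ,$$
with $C$ independent of $\theta$. Iterating with $\theta$ small, we get $\cM(t)\les R^c(t/R)^\delta\|F\|_{L^2}^2$. \qed

\section{A linear estimate in mixed norms}\label{sec-linear}

In this section
$$p_c(n)<p<1+\frac4m,\qquad q_*:=\frac{mp(p-1)}2<q<2p,$$
and we put
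$$a=m\Big(\frac12-\frac1q\Big),\qquad b=m\Big(\frac pq-\frac12\Big),\qquad b'=\frac2p-a .$$
At $q=q_*$ we would have $a=G(p)/p$ and $b=b'=\frac2{p-1}-\frac m2$. Since $1<G(p)<2$ and $q_*<q<2p$,
\begin{equation}\label{ab}
0<b<b'<\frac1p<a<m\Big(\frac12-\frac1{2p}\Big).
\end{equation}

For $R>R_0$ let
$$\|f\|_{B,C;R}=\Big(\frac1R\int_R^{2R}\Big(s^{-m}\int_{S_s}|f|^C\Big)^{B/C}ds\Big)^{1/B},$$
and define
\begin{align*}
\|v\|_{Y_R}&=R^{\frac2{p-1}}\Big(\frac1R\int_\R\|v[U]\|_{2p,q;R}^p\,dU\Big)^{1/p},\\
\|F\|_{Z_R}&=R^{\frac2{p-1}+1}\sum_{j\in\mathbb Z}\Big(\int_j^{j+1}\|F[U]\|_{2,q/p;R}^2\,dU\Big)^{1/2}.
\end{align*}
For $R=R_0$ we use the same formulas, with time slices in place of cones and with the $L^B(\cA_{R_0})$ norm in place of $\|\cdot\|_{B,C;R}$.

\begin{prop}\label{prop-lin}
Let $s<\frac12-\frac1p$ and $\nu>(1-\ga G(p))/p$. If $q$ is close to $q_*$ and $R_0$ is large, the following holds. Let $R,R'\le T_1\le\infty$, and let $F$ be supported in $[0,\infty)\times\cA_R$. Then
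$$\|1_{\{t\le T_1\}}\Box^{-1}F\|_{Y_{R'}}\les\sum_{\max(R,R')\le T\le T_1}\Big(\frac{R'}T\Big)^s\Big(\frac TR\Big)^\nu\|F\|_{Z_R}.$$
\end{prop}

The proof uses an embedding on the dyadic blocks of a cone, which in dimension three requires a Strichartz estimate.

\subsection{A multiplicative Strichartz estimate}

\begin{lem}\label{lem-str}
Let $n=3$, $4\le B<\infty$, $1/A+1/B=1/2$ and $\sigma=1-2/B$. Consider a metric on $\mathbb T^3$ which ranges over a uniformly elliptic set that is bounded in $C^\infty$. Then, with norms over $\R\times\mathbb T^3$,
$$\|f\|_{L^A_tL^B_x}\les\|f\|_{L^2}^{1-\sigma}\big(\|f\|_{H^1}+\|\Box f\|_{L^2}\big)^\sigma .$$
\end{lem}

\begin{proof}
We recall the local Strichartz estimate \cite{Ta}: if $f$ is supported in a time interval of bounded length, then $\|f\|_{L^AL^B}\les\|\Box f\|_{L^1H^{\sigma-1}}$. Let $f_\la$, with $\la\ge1$ dyadic, be the Littlewood-Paley pieces of $f$ with respect to $\Delta$. Put $\alpha_\la=\|f_\la\|_{L^2}$ and $\beta_\la=\la\alpha_\la+\|\Box f_\la\|_{L^2}$. Integration by parts gives $\|\pa_tf_\la\|_{L^2}^2\les\la^2\alpha_\la^2+\alpha_\la\beta_\la$. We claim that
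$$\|f_\la\|_{L^AL^B}\les\alpha_\la^{1-\sigma}\beta_\la^\sigma .$$

If $\beta_\la\le\la^2\alpha_\la$, let $\mu=\beta_\la/(\la\alpha_\la)\in[1,\la]$. Apply the Strichartz estimate after a partition of unity in time at scale $1/\mu$, and square sum. This gives
$$\|f_\la\|_{L^AL^B}\les\la^{\sigma-1}\mu^{-1/2}(\beta_\la+\mu\la\alpha_\la+\mu^2\alpha_\la)\les\la^{\sigma-1/2}(\alpha_\la\beta_\la)^{1/2}.$$
The claim follows, since $\la\le\beta_\la/\alpha_\la$ and $\sigma\ge1/2$.

If $\beta_\la>\la^2\alpha_\la$, Sobolev embedding in $x$ and in $t$ gives
$$\|f_\la\|_{L^AL^B}\les\la^{3\sigma/2}\alpha_\la(\beta_\la/\alpha_\la)^{(1-\sigma)/4}\le\alpha_\la(\beta_\la/\alpha_\la)^{1/4+\sigma/2},$$
and the claim follows again. To conclude, use the Littlewood-Paley inequality $\|f\|_{L^B}^2\les\sum_\la\|f_\la\|_{L^B}^2$ (see \cite[Corollary 2.3]{BGT}) and H\"older's inequality.
\end{proof}

We shall apply this to functions with support in a fixed compact set, after extending the (rescaled) metric from that set to a torus.

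\subsection{An embedding on dyadic blocks}
We rescale by a factor at least $2R_0$, and keep the notation $r,U$ for the rescaled functions.

\begin{lem}\label{lem-block}
Let $0<\tau\le1$ and $A_2\le A_1$. Suppose that, with $L^2$ norms taken over $\{1/2\le r\le4,\ \tau/2\le U\le4\tau\}$ and over its slices,
\begin{gather*}
\|v\|\le A_0,\qquad\tau^{-1/2}\|v\|+\tau^{1/2}(\|\pa v\|+\|\Box v\|)\le A_1,\\
\|v\|+\|\np v\|+\sup_U\|(\cL v)[U]\|\le A_2 .
\end{gather*}
Then
$$\Big(\int_\tau^{2\tau}\|v[U]\|_{2p,q;1}^p\,dU\Big)^{1/p}\les A_0^{b'}A_1^{1-2/p}A_2^a .$$
\end{lem}

\begin{proof}
We use the flow of $V$ to introduce coordinates $(r,\om)\in[1,2]\times\Sp^m$. Let $J$ be the area of $S_r$ relative to that of $S_1$, as a density, and let $f=J^{1/2}v[U]$. Then $J\simeq1$, $|\nabla_\om J|\les1$ and $\pa_rf=J^{1/2}\cL v$. For fixed $U$ put
$$n_0=\|f\|_{L^2},\qquad n_r=\|\pa_rf\|_{L^2},\qquad n_\om=\|f\|_{L^2}+\|\nabla_\om f\|_{L^2}.$$
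By hypothesis and the Sobolev inequality in $U$,
$$\|n_0\|_{L^2_U}\les A_0,\qquad\|n_0\|_{L^\infty_U}\les A_1,\qquad\|n_r\|_{L^\infty_U}+\|n_\om\|_{L^2_U}\les A_2 .$$

Write $f=f_0+f_1$, where $f_0$ is the mean of $f$ in $r$. Since $1-a=b'+(1-2/p)$, the Gagliardo-Nirenberg inequality on the sphere gives
$$\|f_0\|_{L^q_\om}\les n_0^{b'}\,n_0^{1-2/p}\,n_\om^a .$$
As $a+b'=2/p$, H\"older's inequality in $U$ gives the required bound for $f_0$.

For $f_1$ we have $\|f_1\|_{L^2}\les\min(n_0,n_r)$. We use the anisotropic inequality
\begin{equation}\label{GN}
\|f_1\|_{L^B_rL^C_\om}\les\|f_1\|_{L^2}^{1-\beta_1-\beta_2}\,n_r^{\beta_1}n_\om^{\beta_2},\qquad\beta_1=\tfrac12-\tfrac1B,\quad\beta_2=m(\tfrac12-\tfrac1C).
\end{equation}
It holds when $\beta_1,\beta_2>0$ and $\beta_1+\beta_2<1$, as one sees by summing Bernstein's inequality over dyadic frequencies in $r$ and in $\om$. By \eqref{ab}, the pair $(B,C)=(2p,q)$ is allowed.

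\emph{Case 1: $n=2$.} Here $p>3$, so $\frac12-\frac1{2p}\le1-\frac2p$. Thus \eqref{GN} gives $\|f_1\|_{L^{2p}_rL^q_\om}\les n_0^{b'}n_r^{1-2/p}n_\om^a$, which suffices.

\emph{Case 2: $n=3$ and $\tau^{1/2}A_2\le A_0$.} Now \eqref{GN} gives $\|f_1\|_{L^{2p}_rL^q_\om}\les n_r^{1-a}n_\om^a$. The $L^p_U$ norm of this is $\les\tau^{b'/2}A_2\le A_0^{b'}A_2^{1-b'}$, which suffices.

\emph{Case 3: $n=3$ and $A_0<\tau^{1/2}A_2$.} Let $\chi_j(U)$ be a partition of unity on $[\tau,2\tau]$ at the scale $\tau'=\tau A_2/A_1$. Let $v_j=\chi_j(U)\chi(r)v$, where $\chi=1$ on $[1,2]$ and $\chi$ is supported in $(1/2,4)$. By \eqref{factor},
$$\sum_j\big(\|v_j\|_{H^1}+\|\Box v_j\|_{L^2}\big)^2\les\tau^{-1}A_1^2+\tau'^{-2}(\tau A_2^2+A_0^2)\les\tau^{-1}A_1^2 .$$
Lemma \ref{lem-str} with $B=4$, and H\"older's inequality in $U$ on each piece, give
\begin{equation}\label{L4}
\|f\|_{L^2_UL^4_{r,\om}}^2\les\tau'^{1/2}\sum_j\|v_j\|_{L^4}^2\les\tau'^{1/2}\tau^{-1/2}A_0A_1=A_0(A_1A_2)^{1/2}.
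\end{equation}
Let $\vartheta=6/p-2\in(0,1)$. Then $\frac1{2p}=\frac\vartheta4+\frac{1-\vartheta}6$. Define $C$ by $\frac1q=\frac\vartheta4+\frac{1-\vartheta}C$. For the pair $(6,C)$ we have $(1-\vartheta)\beta_1=1-2/p$ and $(1-\vartheta)\beta_2=a-\vartheta/2$. By \eqref{ab}, both $a-\vartheta/2$ and $b'-\vartheta/2=1-1/p-a$ are positive. So H\"older's inequality and \eqref{GN} give
$$\|f_1\|_{L^{2p}_rL^q_\om}\les\|f\|_{L^4_{r,\om}}^\vartheta\,n_0^{b'-\vartheta/2}\,n_\om^{a-\vartheta/2}\,n_r^{1-2/p}.$$
The first three exponents add up to $2/p$. By \eqref{L4}, the $L^p_U$ norm is therefore
$$\les A_0^{b'}A_1^{\vartheta/4}A_2^{a+1-2/p-\vartheta/4}.$$
Since $p>1+\sqrt2>7/3$, we have $\vartheta/4\le1-2/p$, and the proof is complete.
\end{proof}

\subsection{Proof of Proposition \ref{prop-lin}}

\subsubsection{Decomposition of the source}
Suppose that $R>R_0$. On each sphere $\{t\}\times S_{s'}$, use the coordinate $\om=x/|x|$. For $\ell=1,2,4,\dots$, let $\Pi_\ell$ be the projection onto the spherical harmonics of degree in $[\ell-1,2\ell-1)$. Define $F_\ell$ by $\int_{S_{s'}}F_\ell f=\int_{S_{s'}}F\,\Pi_\ell f$. Then $F=\sum F_\ell$. By Sobolev embedding,
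$$\|\Pi_\ell f\|_{L^{(q/p)'}_\om}\les\ell^b\|f\|_{L^2_\om},\qquad
\|\Pi_\ell f\|_{L^{(q/p)'}_\om}\les\ell^{b-1}\|\nabla_\om f\|_{L^2_\om}\quad(\ell\ge2).$$
If $R=R_0$, we use the single piece $F_1=F$, with $\ell=1$.

Next we cut $F_\ell$ into the unit slabs which appear in the definition of $Z_R$. After a translation in time, each piece satisfies \eqref{slab}. By the last display and Lemma \ref{lem-L2}, the $j$-th piece $F_{\ell,j}$ and the solution $v=\Box^{-1}F_{\ell,j}$ satisfy
\begin{equation}\label{piece}
\|F_{\ell,j}\|_{L^2}\le\Lambda,\qquad\|v(t)\|_{L^2}\les\Lambda R\,\ell^{-1}(t/R)^\delta,
\end{equation}
with numbers $\Lambda=\Lambda_{\ell,j}$ such that
\begin{equation}\label{sum}
\sum_j\Lambda_{\ell,j}\les\ell^b\,R^{\frac n2-1-\frac2{p-1}}\|F\|_{Z_R}.
\end{equation}
Since $F$ is supported in $t\ge0$, only translated times $t\les T_1$ occur.

We now fix one piece, and a number $c<2\ga$ close to $2\ga$. We estimate $v$ on $\R\times\cA_{R'}$, separately near the cone and in the interior. Below, $\delta$ denotes an arbitrarily small positive number, which may change from line to line.

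\subsubsection{The region $U\le R'/100$}
Here $v$ vanishes unless $\mu=R'/R\ge1/3$. Write
$$v(t,x)=\Lambda R\,R'^{-n/2}\mu^\delta\,\tilde v(t/R',x/R').$$
We apply \eqref{piece}, and Proposition \ref{prop-energy} with the exponents $1$ and $c$. In the rescaled region $\{1/2\le r\le4,\ 0\le U\le1/25\}$ they give
\begin{gather*}
\|\tilde v\|\les\ell^{-1},\qquad\|U^{1/2}\pa\tilde v\|+\|U^{1/2}\Box\tilde v\|\les\mu^{1/2},\\
\|\np\tilde v\|+\sup_U\|(\cL\tilde v)[U]\|\les\mu^{1-c/2}.
\end{gather*}
For the term $\Box\tilde v$, note that it vanishes unless $\mu\simeq1$ and $U\simeq1/R'$.

Let $\tau_*=10^{-3}(\mu\ell^2)^{-1}$. For dyadic $\tau\ge\tau_*$, Lemma \ref{lem-block} applies with $A_0\simeq\ell^{-1}$, $A_1\simeq\mu^{1/2}$ and $A_2\simeq\mu^{1-c/2}$. There are $O(\log(2+\mu\ell^2))$ such blocks.

To treat $\tau<\tau_*$, observe that $\|\tilde v[U]\|\les\mu^{1/2}$ for some $U\in[\tau_*,2\tau_*]$. Integrating $\pa_t\tilde v$ from this cone, we get $\|\tilde v[U]\|\les\mu^{1/2}\log^{1/2}(8\tau_*/U)$ for $U\le4\tau_*$. So Lemma \ref{lem-block} applies with $A_1\simeq\mu^{1/2}\log^{1/2}(2\tau_*/\tau)$ and $A_0=\tau^{1/2}A_1$. The resulting bounds decay geometrically as $\tau/\tau_*\to0$.

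Altogether, this region contributes to $\|v\|_{Y_{R'}}$ at most
$$C\Lambda R\,R'^{\frac2{p-1}-\frac n2}\,\ell^{-b'+\delta}\mu^{\frac12-\frac1p+(1-\frac c2)a+\delta}.$$
Since $b<b'$, we can sum over $j$ and $\ell$ by \eqref{sum}. The result is $C(R'/R)^{\nu_1+\delta}\|F\|_{Z_R}$, where
$$\nu_1=\frac2{p-1}-\frac m2-\frac1p+\Big(1-\frac c2\Big)a .$$

\subsubsection{The regions $U\simeq T\ges R'$}
Here $t\simeq T$, and $v$ vanishes unless $\mu=T/R\ges1$. Put
$$D_0=\Lambda R\,\ell^{-1}\mu^\delta,\qquad D_1=\Lambda\mu^{-c/2+\delta}.$$
By \eqref{piece} and Proposition \ref{prop-energy}, for $t\simeq T$,
$$\|v(t)\|_{L^2}\les D_0,\qquad\|\pa v(t)\|_{L^2(U\ges T)}+T^{-1}\|v(t)\|_{L^2}\les D_1 .$$
We also have
\begin{equation}\label{ball}
\|v(t)\|_{L^2(r\le8R')}\les D_0^{b'}(R'D_1)^{1-b'} .
\end{equation}
This is clear if $R'\simeq T$. If $R'\ll T$, it follows from the H\"older and Gagliardo-Nirenberg inequalities on $\{r\le t/2\}$.

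Divide the range of $U$ into $O(T/R')$ intervals of length $R'/1000$. Suppose first that $R'>R_0$. For each interval, rescale by $R'$, translate in time, and apply Lemma \ref{lem-block} with $\tau=10^{-3}$. We can take $A_0$ to be the local $L^2$ norm of $v$. We can take $A_1=A_2$ to be a multiple of $\|v\|_{H^1}+\|\Box v\|_{L^2}$ on a slightly larger set, because this controls the flux by the energy identity. The source is present only when $R'\simeq T\simeq R\simeq1$, and its norm is then $O(D_1)$. So by \eqref{ball}, each interval $I$ satisfies
\begin{equation}\label{each}
\Big(\frac1{R'}\int_I\|v[U]\|_{2p,q;R'}^p\,dU\Big)^{1/p}\les R'^{-n/2}D_0^{b'}(R'D_1)^{1-b'} .
\end{equation}

If $R'=R_0$, let $f$ be the product of $v$ with a cutoff function at unit scale. Then
$$\|f\|_{L^p_tL^{2p}_x}\les\|f\|_{L^2}^{1/p}\big(\|f\|_{H^1}+\|\Box f\|_{L^2}\big)^{1-1/p}.$$
For $n=3$ this is Lemma \ref{lem-str} with $B=2p$, since $A=2p'\ge p$. For $n=2$ it follows from the Gagliardo-Nirenberg inequality on $\R^3$ in the form $\|f\|_{L^p_tL^{2p}_x}\les\|f\|_{L^2}^{2/p-1/2}\|f\|_{H^1}^{3/2-2/p}$ when $p<4$, but we prefer an argument valid for all $p<5$. Namely, in the proof of Lemma \ref{lem-str}, replace the Strichartz estimate by the energy estimate and Sobolev embedding, $\|f\|_{L^\infty L^{2p}}\les\|\Box f\|_{L^1H^{\sigma-1}}$ with $\sigma=1-1/p$. The first case of that proof is unchanged. In the second case, Sobolev embedding gives
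$$\|f_\la\|_{L^\infty L^{2p}}\les\la^\sigma\alpha_\la(\beta_\la/\alpha_\la)^{1/4}\le\alpha_\la^{1-\sigma}\beta_\la^\sigma ,$$
because $\la\le(\beta_\la/\alpha_\la)^{1/2}$ and $\sigma\ge1/2$. So the displayed inequality holds for $n=2$ as well. As $b'<1/p$, we obtain \eqref{each} also for $R'=R_0$.

We sum \eqref{each} over the intervals in $\ell^p$, and then over $j$ and $\ell$ by \eqref{sum}. The region $U\simeq T$ contributes at most $C(R'/T)^{s_1}(T/R)^{\nu_2+\delta}\|F\|_{Z_R}$, where
$$s_1=\frac2{p-1}+1-b'-\frac n2-\frac1p,\qquad\nu_2=s_1+\frac1p-\frac c2(1-b').$$

\subsubsection{Conclusion}
Let $q\to q_*$ and $c\to2\ga$. Then
$$s_1\to\frac12-\frac1p,\qquad\nu_1\to\frac{1-\ga G(p)}p,\qquad\nu_2\to\frac{1-\ga G(p)}p-(2\ga-1)\Big(\frac12-\frac1p\Big).$$
So we can arrange that $s_1>s$ and $\max(\nu_1,\nu_2)+\delta<\nu$. This proves the proposition. \qed

\section{Proof of the existence theorem}\label{sec-exist}

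We use the norms of \S\ref{sec-linear} with an exponent $p_1\le p$ in place of $p$, and with weights $\varpi_R\le1$. They are chosen as follows.

If $p>p(n,\ga)$, take $p_1\le p$ in the interval $(p(n,\ga),1+4/m)$. Then Proposition \ref{prop-lin} holds for some $s>0>\nu$. We put $T_1=\infty$, $\varpi_R=1$ and $\ep_1=\ep$.

If $p_c(n)<p\le p(n,\ga)$, take $p_1=p$. We have $(1-\ga G(p))/p<1/(2p)<p/2-1$, because $p>1+\sqrt2$. It suffices to consider $\nu$ close to its lower bound. So we can choose $s<\frac12-\frac1p$ and $\sigma$ with $\nu/p<\sigma<\min(s,\nu)$. For a large finite $T_1$, we put $\varpi_R=(R/T_1)^\sigma$ and $\ep_1=\ep T_1^\nu$.

In both cases, summation of geometric series gives
\begin{equation}\label{kernel}
\sum_{\max(R,R')\le T\le T_1}\Big(\frac{R'}T\Big)^s\Big(\frac TR\Big)^\nu\varpi_R^{p_1}\les\varpi_{R'},\qquad
\ep\sum_{R'\le T\le T_1}\Big(\frac{R'}T\Big)^sT^\nu\les\ep_1\varpi_{R'},
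\end{equation}
where the first sum runs over both $R$ and $T$.

\subsection{Reduction to zero data}
Since $n\le3$ and $p>2$, for small $\ep$ there is a solution $u_{\rm loc}\in C([0,3];H^3)\cap C^1([0,3];H^2)$ of \eqref{eq}, with norm $O(\ep)$. Let $\zeta(t)$ vanish for $t\le1$ and equal $1$ for $t\ge2$. Let $\chi(t)$ equal $1$ for $t\le T_1/8$ and vanish for $t\ge T_1/4$, with $\chi=1$ if $T_1=\infty$. Put $u^0=(1-\zeta)u_{\rm loc}$ and $F^0=[\Box,\zeta]u_{\rm loc}$. We look for a fixed point of
$$\mathcal Tv=\chi\,\Box^{-1}\big(\zeta|v+u^0|^p+F^0\big)$$
among functions supported in $\{t\ge1,\ U\ge-C_0\}$, and in $\{t\le T_1/4\}$ if $T_1<\infty$. We use the norm
$$\|v\|_X=\|v\|_{L^\infty}+\sup_R\varpi_R^{-1}\sum_{j\le2}\|\pa_t^jv\|_{Y_R}.$$
A bounded fixed point agrees with $\zeta u_{\rm loc}$ on $[0,3]$, by uniqueness. Then $u=v+u^0$ solves \eqref{eq} for $t\le T_1/8$.

Only the values of $u^0$ for $t\ge1$ matter, so we may cut it off near $t=0$. Since $H^1\subset L^{2p_1}$, we then have $\|u^0\|_X\les\ep_1$. Also, $F^0$ has compact support, is $O(\ep)$ in $L^\infty$, and $\|\pa_t^jF^0\|_{L^2}\les\ep$ for $j\le2$.

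\subsection{The contraction}
The Sobolev inequality in $U$ gives
$$R^{\frac2{p_1-1}}\Big(\frac1R\sum_j\sup_{j\le U\le j+1}\|f[U]\|_{2p_1,q;R}^{p_1}\Big)^{1/p_1}\les\|f\|_{Y_R}+\|\pa_tf\|_{Y_R}.$$
By H\"older's inequality, it follows that
\begin{equation}\label{prod}
\big\||f_1|^{p_1-2}f_2f_3\big\|_{Z_R}\les\Big(\sum_{j\le1}\|\pa_t^jf_1\|_{Y_R}\Big)^{p_1-2}\Big(\sum_{j\le1}\|\pa_t^jf_2\|_{Y_R}\Big)\|f_3\|_{Y_R}.
\end{equation}
For $|u|\le1$ and $j\le2$, the $j$-th derivative of $u\mapsto|u|^p$ is $O(|u|^{p_1-j})$. So, if $u=v+u^0$ and $\|u\|_X\le1$,
$$\sum_{j\le2}\big\|\pa_t^j(\zeta|u|^p)\big\|_{Z_R}\les\varpi_R^{p_1}\|u\|_X^{p_1}.$$
Let $F=\zeta|u|^p+F^0$ and $f=\Box^{-1}F$. Since $\pa_t$ commutes with $\Box^{-1}$, Proposition \ref{prop-lin} and \eqref{kernel} give
$$\sum_{j\le2}\|1_{\{t\le T_1\}}\pa_t^jf\|_{Y_R}\les\varpi_R\big(\ep_1+\|u\|_X^{p_1}\big).$$

It remains to bound $f$ pointwise. On a unit cube at distance about $R$ from the origin, the $L^{p_1}$ norm is at most the sum of the neighboring $Y_R$ norms times
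$$CR^{\frac3{2p_1}+\frac mq-\frac2{p_1-1}}\les1 .$$
Moreover $(\pa_t^2+\Delta)f=2\pa_t^2f-F$, and $p_1>2\ge(n+1)/2$. So interior elliptic regularity and Sobolev embedding give $\|\chi f\|_{L^\infty}\les\ep_1+\|u\|_X^{p_1}$. Therefore
$$\|\mathcal Tv\|_X\les\ep_1+(\|v\|_X+\ep_1)^{p_1}.$$

For small $\ep_1$, the map $\mathcal T$ thus preserves a ball $\{\|v\|_X\le C\ep_1\}$. This ball is complete for the distance $\sup_R\varpi_R^{-1}\|v-\tilde v\|_{Y_R}$. By \eqref{prod} with $f_3=v-\tilde v$, and Proposition \ref{prop-lin}, $\mathcal T$ has Lipschitz constant $O(\ep_1^{p_1-1})$ for this distance. Hence it has a fixed point.

In the first case this is a global solution for small $\ep$. In the second case it is a solution on $[0,T_1/8]$ whenever $\ep T_1^\nu$ is small. This proves Theorem \ref{thm-exist}. \qed

\begin{thebibliography}{99}

\bibitem{AMW}
E. Adamson, J. Metcalfe and C. Wang.
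The Strauss conjecture for the wave equation with scattering damping.
arXiv:2610.14614, 2026.

\bibitem{BGT}
N. Burq, P. G\'erard and N. Tzvetkov.
Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds.
{\em Amer. J. Math.}, 126:569--605, 2004.

\bibitem{DLR}
M. D'Abbicco, S. Lucente and M. Reissig.
A shift in the Strauss exponent for semilinear wave equations with a not effective damping.
{\em J. Differential Equations}, 259:5040--5073, 2015.

\bibitem{DR}
M. Dafermos and I. Rodnianski.
A new physical-space approach to decay for the wave equation with applications to black hole spacetimes.
In {\em XVIth International Congress on Mathematical Physics}, 421--432. World Scientific, 2010.

\bibitem{DFW}
W. Dai, D. Fang and C. Wang.
Long-time existence for semilinear wave equations with the inverse-square potential.
{\em J. Differential Equations}, 309:98--141, 2022.

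\bibitem{GLS}
V. Georgiev, H. Lindblad and C. D. Sogge.
Weighted Strichartz estimates and global existence for semilinear wave equations.
{\em Amer. J. Math.}, 119:1291--1319, 1997.

\bibitem{Glassey}
R. T. Glassey.
Existence in the large for $\Box u=F(u)$ in two space dimensions.
{\em Math. Z.}, 178:233--261, 1981.

\bibitem{HMV}
A. Hassell, R. Melrose and A. Vasy.
Spectral and scattering theory for symbolic potentials of order zero.
{\em Adv. Math.}, 181:1--87, 2004.

\bibitem{Herbst}
I. Herbst.
Spectral and scattering theory for Schr\"odinger operators with potentials independent of $|x|$.
{\em Amer. J. Math.}, 113:509--565, 1991.

\bibitem{HMSSZ}
K. Hidano, J. Metcalfe, H. F. Smith, C. D. Sogge and Y. Zhou.
On abstract Strichartz estimates and the Strauss conjecture for nontrapping obstacles.
{\em Trans. Amer. Math. Soc.}, 362:2789--2809, 2010.

\bibitem{Ho}
L. H\"ormander.
{\em The analysis of linear partial differential operators IV}.
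Springer, 1985.

\bibitem{IS}
K. Ito and E. Skibsted.
Absence of embedded eigenvalues for Riemannian Laplacians.
{\em Adv. Math.}, 248:945--962, 2013. arXiv:1109.1928.

\bibitem{John}
F. John.
Blow-up of solutions of nonlinear wave equations in three space dimensions.
{\em Manuscripta Math.}, 28:235--268, 1979.

\bibitem{LW}
M. Liu and C. Wang.
The blow up of solutions to semilinear wave equations on asymptotically Euclidean manifolds.
arXiv:1912.02540.

\bibitem{LW2}
M. Liu and C. Wang.
Blow-up for semilinear wave equations on Kerr black hole backgrounds.
arXiv:2212.14302.

\bibitem{MW}
J. Metcalfe and C. Wang.
The Strauss conjecture on asymptotically flat space-times.
{\em SIAM J. Math. Anal.}, 49:4579--4594, 2017.

\bibitem{MP}
E. Mitidieri and S. I. Pokhozhaev.
A priori estimates and blow-up of solutions to nonlinear partial differential equations and inequalities.
{\em Proc. Steklov Inst. Math.}, 234:1--362, 2001.

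\bibitem{Schaeffer}
J. Schaeffer.
The equation $u_{tt}-\Delta u=|u|^p$ for the critical value of $p$.
{\em Proc. Roy. Soc. Edinburgh Sect. A}, 101:31--44, 1985.

\bibitem{Sideris}
T. C. Sideris.
Nonexistence of global solutions to semilinear wave equations in high dimensions.
{\em J. Differential Equations}, 52:378--406, 1984.

\bibitem{SW}
C. D. Sogge and C. Wang.
Concerning the wave equation on asymptotically Euclidean manifolds.
{\em J. Anal. Math.}, 112:1--32, 2010.

\bibitem{Strauss}
W. A. Strauss.
Nonlinear scattering theory at low energy.
{\em J. Funct. Anal.}, 41:110--133, 1981.

\bibitem{Ta}
D. Tataru.
Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients. III.
{\em J. Amer. Math. Soc.}, 15:419--442, 2002.

\bibitem{WaYo}
K. Wakasa and B. Yordanov.
Blow-up of solutions to critical semilinear wave equations with variable coefficients.
{\em J. Differential Equations}, 266:5360--5376, 2019.

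\bibitem{WY}
C. Wang and X. Yu.
Concerning the Strauss conjecture on asymptotically Euclidean manifolds.
{\em J. Math. Anal. Appl.}, 379:549--566, 2011.

\bibitem{YZ}
B. Yordanov and Q. S. Zhang.
Finite time blow up for critical wave equations in high dimensions.
{\em J. Funct. Anal.}, 231:361--374, 2006.

\bibitem{Zhou}
Y. Zhou.
Blow up of solutions to semilinear wave equations with critical exponent in high dimensions.
{\em Chin. Ann. Math. Ser. B}, 28:205--212, 2007.

\end{thebibliography}

\end{document}
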